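\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\df}{def}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\mah}{\mathsf{m}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title[Dense periodic measures for commuting automorphisms]{Dense periodic measures for commuting automorphisms of compact abelian groups}
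\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yaari proved that finitely supported invariant measures are dense among all invariant probability measures of a compact abelian group automorphism with the descending chain condition. We consider the same problem for actions of $\Z^d$. For every $d$, we show that an invariant measure is a limit of finitely supported invariant measures if and only if its image in the Pinsker factor is. When the action has completely positive entropy, measures on single finite orbits are dense. No expansiveness is assumed. We then show that the unrestricted statement is false for every $d\ge2$. As a consequence, there is a finitely generated metabelian group that is not Hilbert-Schmidt stable, which answers a question of Levit and Vigdorovich. Such a group can even be chosen to be permutation stable.
\end{abstract}

\maketitle

\section{Introduction}
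\subsection*{Dense periodic measures and entropy}
An \emph{algebraic $\Z^d$-action} $(X,T)$ is an action $n\mapsto T^n$ of $\Z^d$ by continuous automorphisms of a compact metrizable abelian group $X$. It satisfies the \emph{descending chain condition} (\emph{dcc}) if every decreasing sequence of closed invariant subgroups is eventually constant. Let $\M_T(X)$ be the space of invariant Borel probability measures with the weak-* topology, and call its finitely supported elements \emph{periodic measures}. The action has \emph{dense periodic measures} if these are dense in $\M_T(X)$. It has \emph{dense ergodic periodic measures} if those carried by a single orbit are already dense. Ergodicity and entropy properties of an action always refer to Haar measure.

Building on work of Marcus \cite{marcus} on the torus, Yaari \cite[Theorem 1.1]{yaari} showed that for $d=1$ the dcc implies dense periodic measures, and dense ergodic periodic measures if the action is ergodic. Levit and Vigdorovich \cite[Question 5]{LV} asked whether the dcc implies dense periodic measures for every $d$.

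For $d\ge2$, positive results come mainly from specification. Lind and Schmidt \cite{LS} proved strong specification for expansive actions with completely positive entropy, and Lind, Schmidt and Verbitskiy \cite{LSV1} extended this to certain nonexpansive actions. The method needs summable homoclinic points. For the action defined by an irreducible Laurent polynomial $f$, nonzero such points exist exactly when the zeros of $f$ on the unit torus form a set of dimension at most $d-2$ \cite{LSV2}. This excludes, for instance, $f=3-u_1-u_1^{-1}-u_2-u_2^{-1}$.

Our first result extends Yaari's theorem to every rank, with no assumption of this kind. Recall that $X$ has a largest closed invariant subgroup with completely positive entropy. The quotient by this subgroup has zero entropy and is called the \emph{Pinsker factor} \cite[Section 6]{LSW}.

\begin{theorem}\label{thm main}
Let $d\ge1$, let $(X,T)$ be an algebraic $\Z^d$-action satisfying the dcc, and let $Y\le X$ be a closed invariant subgroup with completely positive entropy.
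\begin{enumerate}
\item A measure $\mu\in\M_T(X)$ is a limit of periodic measures if and only if its image on $X/Y$ is. In particular, $(X,T)$ has dense periodic measures if and only if its Pinsker factor does.
\item If $(X,T)$ has completely positive entropy, then it has dense ergodic periodic measures.
\end{enumerate}
\end{theorem}

To recover \cite[Theorem 1.1]{yaari}, note that for $d=1$ completely positive entropy is the same as ergodicity. Moreover, there is an ergodic $Y$ for which $\Z\ltimes\widehat{X/Y}$ is finitely generated and virtually nilpotent \cite[Proposition 3.3]{yaari}, and then $X/Y$ has dense periodic measures by \cite{LV}.

Theorem \ref{thm main} rests on a tracing property which takes the place of Yaari's partial specification. It says that a periodic configuration which is an orbit up to a small mean error is close in the mean to a periodic orbit (Definition \ref{def pms}).

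\begin{theorem}\label{thm shadowing}
Every algebraic $\Z^d$-action with completely positive entropy that satisfies the dcc has periodic mean shadowing.
\end{theorem}

The condition on the Pinsker factor is automatic in rank one. The next result shows that it is not automatic in any higher rank, so the question of Levit and Vigdorovich has a negative answer. For $f$ in $R_d=\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$, let $X_f$ be the dual group of $R_d/(f)$ with its shift action.

\begin{theorem}\label{thm counter}
Let $d\ge2$ and $f=(u_1-1)^2(u_2-1)^2(u_1-u_2)\in R_d$. The group $X_f$ is connected, and the $\Z^d$-action on it is ergodic and satisfies the dcc, but it does not have dense periodic measures.
\end{theorem}

Thus the dcc implies dense periodic measures for $\Z^d$-actions precisely when $d=1$. The obstruction is arithmetic: we construct an invariant measure whose periodic approximations would produce a rational square root of $2$. In rank three the same obstruction occurs in an expansive action on a Cantor group.

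\begin{theorem}\label{thm finite}
There is a $\Z^3$-set $\Omega$ with finitely many orbits such that, for every finite set $A$ with $|A|\ge2$, the shift action of $\Z^3$ on $A^\Omega$ does not have dense periodic measures.
\end{theorem}

These examples are not mixing. We do not settle the problem for mixing actions of zero entropy, such as the $\times2,\times3$ solenoid, or for higher rank actions on tori.

\subsection*{Hilbert-Schmidt stability}
A group is \emph{Hilbert-Schmidt stable} if its approximate finite-dimensional unitary representations are close to true ones in the normalized Hilbert-Schmidt norm; see \cite[Section 9]{LV} for the formal definition. \emph{Permutation stability} is the analogous notion for symmetric groups with the normalized Hamming metric.

Using the character criterion of Hadwin and Shulman \cite{HS}, Levit and Vigdorovich showed that their question is equivalent to asking whether all finitely generated metabelian groups are Hilbert-Schmidt stable. Stability is known for free metabelian groups and lamplighter groups \cite{LV} (see \cite{DV} for a quantitative result), and for finitely generated groups $\Z\ltimes G$ with $G$ abelian \cite[Corollary 1.5]{yaari}. Eckhardt \cite{eckhardt} found finitely generated residually finite solvable groups that are not stable, but these are not metabelian.

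\begin{corollary}\label{cor hs}
The following finitely generated metabelian groups are not Hilbert-Schmidt stable:
\begin{enumerate}
\item the torsion-free group $\Z^2\ltimes R_2/\big((u_1-1)^2(u_2-1)^2(u_1-u_2)\big)$;
\item the permutational wreath product $\Z^3\ltimes\bigoplus_\Omega\Z/2\Z$, with $\Omega$ as in Theorem \ref{thm finite}.
\end{enumerate}
The second group is permutation stable.
\end{corollary}

The last assertion is a case of a theorem of Levit and Lubotzky \cite{LL}. Eckhardt and Shulman \cite{ES} gave a finitely generated amenable group that is Hilbert-Schmidt stable and not permutation stable. Hence neither kind of stability implies the other, even for finitely generated amenable groups.

\subsection*{Outline and organization of the paper}
Section \ref{sec pre} fixes notation and states the results we quote. In Section \ref{sec pms} we define periodic mean shadowing and show that it passes to quotients and extensions, following the scheme used for partial specification in \cite{yaari}. This reduces Theorem \ref{thm shadowing} to the groups $X_f$. These are treated in Section \ref{sec cpe}, where Bernoullicity and concentration of measure replace the stable and unstable subspaces of rank one. Theorem \ref{thm main} is deduced in Section \ref{sec dpm}. Section \ref{sec counter} proves Theorem \ref{thm counter}, and Section \ref{sec other} proves Theorem \ref{thm finite} and Corollary \ref{cor hs}. The last two sections do not use Sections \ref{sec pms}--\ref{sec dpm}.

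\section{Preliminaries}\label{sec pre}
A function on $\Z^d$ is \emph{periodic} if it is invariant under a finite index subgroup, and $\E_n$ denotes its mean over a period. A point $x$ is \emph{periodic} if its orbit is finite, and we then write $\m_x=\E_n\delta_{T^nx}$. The periodic measures are the convex combinations of the measures $\m_x$. We put $Q_K=\{0,\dots,K-1\}^d$.

On a compact abelian group $X$ we fix a compatible translation-invariant metric bounded by $1$, and write $|x|$ for the distance from $x$ to $0$. Closed subgroups carry the restricted metric, and quotients carry the metric $|x+Y|=\min_{y\in Y}|x+y|$. For $t\in\T=\R/\Z$ we write $\|t\|$ for the distance to $0$ and $e(t)=e^{2\pi it}$. For periodic $v:\Z^d\to\T$ we set $\|v\|_1=\E_n\|v(n)\|$.

Invariant measures lift along any continuous equivariant surjection of compact $\Z^d$-spaces: take any lift, average it over $Q_K$, and pass to an accumulation point. Consequently, dense periodic measures pass to continuous factors.

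\subsection{Algebraic actions}
The dual group $\widehat X$ of an algebraic $\Z^d$-action is an $R_d$-module, and the dcc holds exactly when this module is finitely generated. The dcc passes to closed invariant subgroups and to quotients, and it implies that periodic points are dense; see \cite{KS} and \cite[Theorem 5.7]{schmidt}.

Let $\sigma$ be the shift on $\T^{\Z^d}$, given by $(\sigma^kx)(n)=x(n+k)$. For $g=\sum g_ku^k\in R_d$ put $gx=\sum g_k\sigma^kx$. The characters of $\T^{\Z^d}$ are the functions $\chi_g(x)=e((gx)(0))$, and $X_f=\{x:fx=0\}$. The logarithmic Mahler measure of $f\ne0$ is
\[\mah(f)=\int_{\T^d}\log|f(e(t_1),\dots,e(t_d))|\,dt.\]
It is nonnegative, and $\mah(fg)=\mah(f)+\mah(g)$. We use the following known facts.

\begin{enumerate}
\item[(F1)] For $f\neq0$, the entropy of $X_f$ is $\mah(f)$. If $f$ is irreducible and $g\notin(f)$, then $X_f\cap X_g$ has zero topological entropy \cite{LSW}, \cite[Section 18]{schmidt}.
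\item[(F2)] An action with the dcc and completely positive entropy is a quotient of an action $X'$ with the dcc of the following form. There is a finite chain of closed invariant subgroups from $0$ to $X'$, each of whose successive quotients is isomorphic to some $X_f$, where either $f=0$ or $f$ is irreducible with $\mah(f)>0$. These $X_f$ have completely positive entropy \cite[Theorem 6.5]{LSW}, \cite[Corollary 6.3]{schmidt}.
\item[(F3)] An algebraic $\Z^d$-action with completely positive entropy is measurably isomorphic to a Bernoulli shift (Rudolph and Schmidt \cite{RS}). If the entropy is finite, the alphabet can be taken finite \cite{OW}.
\item[(F4)] For $0\ne f\in R_d$, the one-variable Laurent polynomial $f(t,t^b,\dots,t^{b^{d-1}})$ is nonzero for large $b\in\N$, and its logarithmic Mahler measure tends to $\mah(f)$ as $b\to\infty$ (Lawton \cite{lawton}).
\end{enumerate}
We also need a standard consequence of the bounded differences inequality \cite{mcdiarmid}.
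\begin{enumerate}
\item[(F5)] Let $\kappa$ be a probability measure on a finite set $A$. If $S,S'\subseteq A^N$ both have $\kappa^N$-measure at least $e^{-\eta N}$, then some element of $S$ and some element of $S'$ differ in at most $\sqrt{2\eta}\,N$ coordinates.
\end{enumerate}

Periodic points of a quotient need not lift to periodic points, but they do so approximately.

\begin{lemma}\label{lem lift}
Suppose that $(X,T)$ satisfies the dcc, and let $\pi:X\to X/Y$ be the quotient by a closed invariant subgroup. For every periodic $\bar z\in X/Y$ and $\eps>0$ there is a periodic $z\in X$ with $|T^n\pi(z)-T^n\bar z|<\eps$ for all $n\in\Z^d$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the stabilizer of $\bar z$. The dual of the group of $\Lambda$-fixed points in $X/Y$ is a finitely generated $\Z[\Z^d/\Lambda]$-module, hence a finitely generated abelian group. Torsion points are therefore dense among the $\Lambda$-fixed points. The $T^n$ induce only finitely many maps on these points, so we may assume that $\bar z$ is torsion. Its orbit then generates a finite invariant subgroup, whose preimage $X'\le X$ satisfies the dcc. The set $\pi^{-1}(\bar z)$ is open in $X'$ and so contains a periodic point.
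\end{proof}

\section{Periodic mean shadowing}\label{sec pms}
This section introduces our tracing property and proves its two permanence properties. The definition is a periodic version of Blank's average shadowing \cite{blank}, and is close in spirit to the partial shadowing of \cite{yaari}.

\begin{definition}\label{def pms}
Let $(X,T)$ be an algebraic $\Z^d$-action and let $e_1,\dots,e_d$ be the standard basis of $\Z^d$. The \emph{defect} of a periodic map $\xi:\Z^d\to X$ is
\[\df(\xi)=\max_{i}\E_n|\xi(n+e_i)-T^{e_i}\xi(n)|.\]
We say that $\xi$ is \emph{$\eps$-shadowed} if $\E_n|\xi(n)-T^nx|<\eps$ for some periodic point $x\in X$, of any period. The action has \emph{periodic mean shadowing} if for every $\eps>0$ there is $\delta>0$ such that every periodic map of defect less than $\delta$ is $\eps$-shadowed.
\end{definition}

For sequences of periodic maps, write $\xi_j(n)\approx\xi'_j(n)$ if $\E_n|\xi_j(n)-\xi'_j(n)|\to0$ as $j\to\infty$. By uniform continuity and Markov's inequality, this relation is independent of the metric and is preserved by continuous maps. In particular,
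\begin{equation}\label{eq steps}
\df(\xi_j)\to0\quad\Longrightarrow\quad \xi_j(n+k)\approx T^k\xi_j(n)\quad\text{for each fixed }k\in\Z^d.
\end{equation}
Periodic mean shadowing says that whenever $\df(\xi_j)\to0$, there are periodic points $x_j$ with $\xi_j(n)\approx T^nx_j$.

A periodic family $(x_l)_{l\in\Z^d}$ in $X$ and an integer $K\ge1$ determine the \emph{$K$-block map}
\[\xi(Kl+k)=T^kx_l\qquad(l\in\Z^d,\ k\in Q_K),\]
whose defect is at most $1/K$. Block maps play the role of specifications.

\begin{lemma}\label{lem quotient}
Periodic mean shadowing passes to quotients by closed invariant subgroups.
\end{lemma}
\begin{proof}
Suppose $X$ has the property, and let $\eps>0$. Choose $K$ so that every $K$-block map in $X$ is $\eps$-shadowed. Every $K$-block map in $X/Y$ lifts to one in $X$, so it is $\eps$-shadowed too. Now let $\xi_j$ be periodic maps into $X/Y$ with $\df(\xi_j)\to0$. The mean distance from $\xi_j$ to the $K$-block map of the family $(\xi_j(Kl))_l$ is at most
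\[\sum_{k\in Q_K}\E_n|\xi_j(n+k)-T^k\xi_j(n)|,\]
which tends to $0$ by \eqref{eq steps}. Thus $\xi_j$ is $2\eps$-shadowed for large $j$.
\end{proof}

\begin{proposition}[cf.\ {\cite[Proposition 4.5]{yaari}}]\label{prop extension}
Suppose that $(X,T)$ satisfies the dcc and that $Y$ is a closed invariant subgroup. If $Y$ and $X/Y$ have periodic mean shadowing, then so does $X$.
\end{proposition}
\begin{proof}
Let $\df(\xi_j)\to0$. Shadowing in $X/Y$ and Lemma \ref{lem lift} give periodic points $z_j\in X$ with $\pi(\xi_j(n)-T^nz_j)\approx0$. Choose, periodically in $n$, a point $\eta_j(n)\in Y$ nearest to $\xi_j(n)-T^nz_j$. Then $\eta_j(n)\approx\xi_j(n)-T^nz_j$. The map on the right has the same defect as $\xi_j$, so $\df(\eta_j)\to0$. Hence $\eta_j(n)\approx T^ny_j$ for some periodic $y_j\in Y$, and $\xi_j(n)\approx T^n(z_j+y_j)$.
\end{proof}

\section{Shadowing for actions with completely positive entropy}\label{sec cpe}
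Throughout this section $f\in R_d$ is irreducible, $h=\mah(f)>0$, and $\lambda$ is the Haar measure of $X_f$, viewed as a measure on $\T^{\Z^d}$. Theorem \ref{thm shadowing} will follow from the next statement.

\begin{proposition}\label{prop stable}
If $v_j\in\T^{\Z^d}$ are periodic and $\|fv_j\|_1\to0$, then there are periodic points $x_j\in X_f$ with $\|v_j-x_j\|_1\to0$.
\end{proposition}

The proof has three steps.
\begin{enumerate}
\item We find finite groups $P_j$ of periodic points of $X_f$ that carry almost all of the entropy.
\item We show that most points of $P_j$, and most points of $v_j+P_j$, are nearly equidistributed for $\lambda$.
\item We code both sets in a Bernoulli shift. Concentration of measure then forces them to be close to each other, so $v_j$ is close to $P_j$.
\end{enumerate}

\subsection{Large groups of periodic points}
Let $L$ be the sum of the absolute values of the coefficients of $f$. For $0<r<1/L$ put
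\[\omega(r)=Lr\log\frac1{Lr}+\log\frac{1+Lr}{1-Lr},\]
so that $\omega(r)\to0$ as $r\to0$. The following is a variant of \cite[Theorem 21.1]{schmidt} with control on the periods and on separation.

\begin{lemma}\label{lem count}
For all $c\in\N$ and $\eps>0$ there are a subgroup $\Lambda\le c\Z^d$, of finite index $N$ in $\Z^d$, and a finite invariant subgroup $P\le X_f$ fixed pointwise by $\Lambda$, such that
\[|P|\ge e^{N(h-\eps)},\qquad |\{x\in P:\|x\|_1\le r\}|\le e^{N(\omega(r)+\eps)}\quad(0<r<1/L).\]
\end{lemma}
\begin{proof}
Define $f_c$ by
\[f_c(u_1^c,\dots,u_d^c)=\prod_{w_1^c=\dots=w_d^c=1}f(w_1u_1,\dots,w_du_d).\]
Its coefficients are Galois-invariant algebraic integers, so $f_c\in R_d$. Also $\mah(f_c)=c^dh$. By (F4) there is $a\in\Z^d$ with $a_1=1$ such that $g(t)=f_c(t^{a_1},\dots,t^{a_d})$ is nonzero and $\mah(g)>c^d(h-\eps)$. If $g$ has leading coefficient $g_*$ and nonzero roots $\theta_i$, then
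\[\Pi_q:=\prod_{\zeta^q=1,\ \zeta\ne1}|g(\zeta)|=|g_*|^{q-1}\prod_i|1+\theta_i+\dots+\theta_i^{q-1}|.\]
By recurrence of rotations, we can let $q\to\infty$ along integers $q\equiv1\pmod c$ so that $\theta_i^q\to\theta_i$ whenever $|\theta_i|=1$. The factor belonging to such a root equals $q$ if $\theta_i=1$, and tends to $1$ otherwise. Jensen's formula gives $\frac1q\log\Pi_q\to\mah(g)$. Fix a large $q$ in this sequence, so that with $N=c^dq$ we have $\Pi_q\ge e^{N(h-\eps)}$ and $q^{c^d}\le e^{\eps N}$.

Let $\Lambda=\{n\in c\Z^d:a\cdot n\equiv0\bmod q\}$. Then $\Gamma=\Z^d/\Lambda\cong(\Z/c\Z)^d\times\Z/q\Z$ has order $N$, and $H=c\Z^d/\Lambda$ has order $q$. Let $V\subseteq\R^\Gamma$ consist of the functions with sum zero on every coset of $H$. Its complexification has as a basis the characters $n\mapsto w^n\zeta^{a\cdot n}$ with $w_i^c=1$, $\zeta^q=1$ and $\zeta\ne1$. These are eigenvectors of $f$, with eigenvalues $f(w_1\zeta^{a_1},\dots,w_d\zeta^{a_d})$. Therefore
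\[|\det(f|_V)|=\prod_{\zeta^q=1,\ \zeta\ne1}|g(\zeta^c)|=\Pi_q\ne0.\]
Let $P$ be the kernel of $f$ on the torus $V/(V\cap\Z^\Gamma)\subseteq\T^\Gamma$. It is an invariant subgroup of $X_f$ of order $\Pi_q$.

For $x\in P$ with $\|x\|_1\le r$, let $\tilde x\in[-\frac12,\frac12)^\Gamma$ be its lift. Since $f$ is injective on $V$, the lift is determined by $f\tilde x$ together with its sums over the cosets of $H$. These sums are integers in $[-q/2,q/2)$, which leaves at most $q^{c^d}$ possibilities for them. The vector $f\tilde x$ is integral and has $\ell^1$-norm at most $sN$, where $s=Lr<1$. The number of such vectors is at most
\[s^{-sN}\Big(\sum_{k\in\Z}s^{|k|}\Big)^N=e^{N\omega(r)}.\qedhere\]
\end{proof}

\subsection{Equidistribution}
Let $(v_j)$ be as in Proposition \ref{prop stable}. Choose a multiple $c_j$ of $j!$ such that $c_j\Z^d$ fixes $v_j$. Let $\Lambda_j,N_j,P_j$ be given by Lemma \ref{lem count} with $c=c_j$ and $\eps=1/j$. For earlier results on the equidistribution of periodic points, see \cite{ward,dimitrov}.

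\begin{lemma}\label{lem equi}
For every weak-* neighborhood $U$ of $\lambda$, the proportion of $x\in P_j$ with $\m_{v_j+x}\in U$ tends to $1$. The same holds with $0$ in place of $v_j$.
\end{lemma}
\begin{proof}
We first claim that if $g\notin(f)$, then $\chi_g$ is nontrivial on $P_j$ for all large $j$. Otherwise, by invariance, $P_j\subseteq X_f\cap X_g$ for infinitely many $j$. Fix $r$ with $\omega(r)<h/2$. By (F1), for some $K$ we can partition $X_f\cap X_g$ into at most $e^{hK^d/4}$ sets, on each of which every coordinate in $Q_K$ varies by at most $r$. For $j\ge K$, the group $\Z^d/\Lambda_j$ is tiled by $N_j/K^d$ translates of $Q_K$. Hence $P_j$ splits into at most $e^{hN_j/4}$ sets of $\|\cdot\|_1$-diameter at most $r$. Lemma \ref{lem count} gives $h-1/j\le3h/4+1/j$, which fails for large $j$. This proves the claim.

It suffices to show that for each $g\in R_d$, the integral $\int\chi_g\,d\m_{v_j+x}$ converges in probability to $\int\chi_g\,d\lambda$, where $x$ is uniform in $P_j$. If $g\in(f)$, then $g(v_j+x)=gv_j$ and $\|gv_j\|_1\to0$, so the integral tends to $1$.

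Suppose $g\notin(f)$. For $n\ne n'$ we have $\mah(u^n-u^{n'})=0<h$, so $(u^n-u^{n'})g\notin(f)$. By the claim, the size $s_j$ of the $\Z^d$-orbit of $\chi_g|_{P_j}$ tends to infinity. Orthogonality of characters shows that
\[\frac1{|P_j|}\sum_{x\in P_j}\big|\E_n\chi_{u^ng}(v_j+x)\big|^2\]
is at most the density of pairs $(n,n')$ for which $\chi_{u^ng}$ and $\chi_{u^{n'}g}$ agree on $P_j$. This density is $1/s_j$, which tends to $0$. The argument applies equally to the zero sequence.
\end{proof}

\subsection{Concentration}
The last step adapts the blowing-up property of Bernoulli processes (see Marton and Shields \cite{MS}) to cosets of $P_j$.

\begin{proof}[Proof of Proposition \ref{prop stable}]
By (F1)--(F3) there is a measurable isomorphism $\Psi$ from $(X_f,\lambda)$ to a Bernoulli shift $(A^{\Z^d},\kappa^{\Z^d})$, where $A$ is finite and $\kappa$ has full support and entropy $h$. Write $\Psi(x)(n)=\psi(\sigma^nx)$.

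Fix $\eps>0$. Since $x(0)$ is a measurable function of $\Psi(x)$, there are a finite set $W\subseteq\Z^d$ and a map $\phi:A^W\to\T$ with
\begin{equation}\label{eq code1}
\int\big\|x(0)-\phi(\Psi(x)|_W)\big\|\,d\lambda(x)<\eps.
\end{equation}
Choose $\eta>0$ with $|W|\sqrt{2\eta}<\eps$, and then $r>0$ with $\omega(2r)<\eta/3$. Choose a finite set $W'$ and a map $\phi':A^{W'}\to\T$ with
\begin{equation}\label{eq code2}
\int\big\|x(0)-\phi'(\Psi(x)|_{W'})\big\|\,d\lambda(x)<r.
\end{equation}
Since $\kappa$ has entropy $h$, we also have
\begin{equation}\label{eq code3}
\int-\log\kappa(\psi(x))\,d\lambda(x)<h+\eta/3.
\end{equation}
These three strict inequalities survive a change of $\psi$ on a set of sufficiently small measure. Borel sets with $\lambda$-null boundary form an algebra that generates the Borel $\sigma$-algebra. We may therefore replace $\psi$ by a Borel map $\T^{\Z^d}\to A$ that is continuous at $\lambda$-almost every point, redefine $\Psi$ accordingly, and retain \eqref{eq code1}--\eqref{eq code3}. From now on we use only these inequalities.

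Call a periodic point $w\in\T^{\Z^d}$ \emph{good} if \eqref{eq code1}--\eqref{eq code3} hold with $\m_w$ in place of $\lambda$. The integrands are bounded and continuous $\lambda$-almost everywhere, so the inequalities hold throughout a weak-* neighborhood of $\lambda$. Let $C$ be either $P_j$ or $v_j+P_j$. By Lemma \ref{lem equi}, at least half of the points of $C$ are good when $j$ is large.

Let $S_C\subseteq A^{\Z^d/\Lambda_j}$ be the image under $\Psi$ of the good points of $C$. By \eqref{eq code2}, two good points with the same image are at $\|\cdot\|_1$-distance less than $2r$. So each element of $S_C$ has at most $e^{N_j(\omega(2r)+1/j)}$ good preimages in $C$. By \eqref{eq code3}, each element of $S_C$ has product measure at least $e^{-N_j(h+\eta/3)}$. Thus, for large $j$,
\[\kappa^{N_j}(S_C)\ge\tfrac12e^{N_j(h-1/j)}\,e^{-N_j(\eta/3+1/j)}\,e^{-N_j(h+\eta/3)}\ge e^{-\eta N_j}.\]
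By (F5), there are good points $w\in v_j+P_j$ and $w'\in P_j$ whose images differ on a set of density at most $\sqrt{2\eta}$. The images then agree on $n+W$ for all $n$ outside a set of density at most $|W|\sqrt{2\eta}<\eps$. Applying \eqref{eq code1} to $w$ and $w'$ gives $\|w-w'\|_1<3\eps$. Since $w-w'\in v_j+P_j$, the point $v_j$ lies within $3\eps$ of $P_j$ for all large $j$. As $\eps$ was arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm shadowing}]
By (F2), Lemma \ref{lem quotient} and Proposition \ref{prop extension}, it is enough to treat $X_f$, with $f$ as above or $f=0$. Let $\xi_j:\Z^d\to X_f$ be periodic with $\df(\xi_j)\to0$, and put $v_j(n)=\xi_j(n)(0)$. By \eqref{eq steps}, $v_j(n+k)\approx\xi_j(n)(k)$ for each $k$. Since $f\xi_j(n)=0$, it follows that $\|fv_j\|_1\to0$. Take $x_j$ from Proposition \ref{prop stable}, or $x_j=v_j$ if $f=0$. Then $(\sigma^nx_j)(k)\approx\xi_j(n)(k)$ for each $k$. In the product topology this means that $\sigma^nx_j\approx\xi_j(n)$.
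\end{proof}

\section{Dense periodic measures}\label{sec dpm}
We now deduce Theorem \ref{thm main}. As in \cite[Section 7]{yaari}, we lift a periodic point from $X/Y$ and correct it by a periodic point of $Y$. We choose the corrections at random, which removes the need for any information about the dynamics or the periods in $X/Y$.

Let $d_W$ be the Wasserstein distance between probability measures on a compact metric space, that is, the least expected distance in a coupling. It induces the weak-* topology.

\begin{proof}[Proof of Theorem \ref{thm main}]
(1) Let $\pi:X\to X/Y$ be the projection. It takes periodic measures to periodic measures, which gives one implication. Conversely, suppose that $\pi_*\mu$ is a limit of periodic measures. Fix $\eps>0$. By Theorem \ref{thm shadowing}, there is $K$ such that every $K$-block map in $Y$ is $\eps$-shadowed in $Y$.

By Lemma \ref{lem lift}, there are periodic measures $\nu_j$ on $X$ with $\pi_*\nu_j\to\pi_*\mu$. Choose also finitely supported probability measures $\mu'_j\to\mu$, not necessarily invariant. Then $d_W(\pi_*\nu_j,\pi_*\mu'_j)\to0$. Lifting optimal couplings, we obtain random points $z_j,x_j$ with laws $\nu_j,\mu'_j$ such that the expectation of $|\pi(x_j-z_j)|$ tends to $0$. For each of the finitely many values of $x_j-z_j$ choose a nearest point of $Y$, and call the resulting random point $y_j$. The law $\mu_j$ of $z_j+y_j$ converges to $\mu$. Since $\mu$ is invariant,
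\begin{equation}\label{eq average}
\bar\mu_j:=K^{-d}\sum_{k\in Q_K}T^k_*\mu_j\longrightarrow\mu.
\end{equation}

Fix $j$, and let $S$ be the support of $\nu_j$. Choose a random map $\theta:S\to Y$ such that $\theta(s)$ has the conditional law of $y_j$ given $z_j=s$. Independently, choose $z$ with law $\nu_j$. The pair $(z,\theta)$ takes finitely many values. For each of them, let $\xi$ be the $K$-block map of the periodic family $(\theta(T^{Kl}z))_l$, and let $w\in Y$ be a periodic point that $\eps$-shadows $\xi$. Then $z+w$ is periodic and
\begin{equation}\label{eq corrected}
\E_n\big|T^n(z+w)-(T^nz+\xi(n))\big|<\eps.
\end{equation}
For $n=Kl+k$ with $k\in Q_K$ we have
\[T^nz+\xi(n)=T^k\big(T^{Kl}z+\theta(T^{Kl}z)\big).\]
The point $T^{Kl}z$ has law $\nu_j$ and is independent of $\theta$, so $T^nz+\xi(n)$ has law $T^k_*\mu_j$. Let $\rho_j$ be the expectation of $\m_{z+w}$, which is a periodic measure. Taking expectations in \eqref{eq corrected} yields $d_W(\rho_j,\bar\mu_j)\le\eps$. By \eqref{eq average}, $d_W(\rho_j,\mu)<2\eps$ for large $j$, as required. The statement about the Pinsker factor follows because invariant measures lift.

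(2) Let $\mu\in\M_T(X)$ and $\eps>0$, and choose $K$ as above with $Y=X$. Take measures $\mu_j\to\mu$ of the form $\frac1s\sum_{i=0}^{s-1}\delta_{y_i}$, with $s$ and the $y_i$ depending on $j$, and define $\bar\mu_j$ by \eqref{eq average}. The $K$-block map $\xi$ of the family $(y_{l_1\bmod s})_{l\in\Z^d}$ satisfies $\E_n\delta_{\xi(n)}=\bar\mu_j$. If the periodic point $w$ $\eps$-shadows $\xi$, then $d_W(\m_w,\bar\mu_j)\le\eps$. Hence $d_W(\m_w,\mu)<2\eps$ for large $j$.
\end{proof}

\section{Algebraic actions without dense periodic measures}\label{sec counter}
In this section we prove Theorem \ref{thm counter}. We write down a system of local equations on $\Z^2$ that has a solution but no approximate periodic solutions, and then realize it in an algebraic action.

For a function $F$ on $\Z^2$ put
\[D_hF(m,n)=F(m+h,n)-F(m,n),\qquad D'_hF(m,n)=F(m,n+h)-F(m,n).\]
A sequence in $\T$ is \emph{affine} if it has the form $m\mapsto c+m\theta$, and $\theta$ is its \emph{slope}. A function $F:\Z^2\to\T$ is \emph{affine in $m$} if every $F(\cdot,n)$ is affine, and \emph{affine in $n$} if every $F(m,\cdot)$ is affine. We write $\{t\}=t-\fl t$ for real $t$.

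\subsection{A system of local equations}
Put $\alpha=\sqrt2$. For functions $x,y:\Z\to[0,1]$, $z:\Z\to\T$ and $F,G:\Z^2\to\T$, consider the following equations in $\T$. Products are computed in $\R$ and then reduced modulo $1$.
\begin{align}
x(m)+y(n)&=z(m+n),\label{E1}\\
z(m+n+1)-z(m+n)&=\alpha,\label{E2}\\
D'_1F(m,n)&=\big(\alpha+y(n)-y(n+1)\big)\,x(m),\label{E3}\\
D_1G(m,n)&=\big(\alpha+x(m)-x(m+1)\big)\,y(n),\label{E4}\\
F(m,n)+G(m,n)&=-x(m)\,y(n).\label{E5}
\end{align}
The \emph{error} of $(x,y,z,F,G)$ at $(m,n)$ is the sum, over the five equations, of the distance in $\T$ between the two sides. The error vanishes everywhere for
\begin{equation}\label{eq model}
x(m)=y(m)=\{m\alpha\},\quad z(m)=m\alpha,\quad F(m,n)=m\alpha\fl{n\alpha},\quad G(m,n)=n\alpha\fl{m\alpha}.
\end{equation}
Indeed, \eqref{E3} and \eqref{E4} hold because $\alpha+\{n\alpha\}-\{(n+1)\alpha\}$ is the integer $\fl{(n+1)\alpha}-\fl{n\alpha}$. Equation \eqref{E5} follows from $\alpha^2\in\Z$ and the identity
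\begin{equation}\label{eq bracket}
\{a\}\{b\}\equiv ab-a\fl b-b\fl a\pmod1,
\end{equation}
which is familiar from the theory of generalized polynomials and the Heisenberg nilmanifold \cite{BL}.

\begin{proposition}\label{prop obstruction}
There is $\eps_0>0$ such that every tuple $(x,y,z,F,G)$ of periodic functions, with $F$ affine in $m$ and $G$ affine in $n$, has mean error at least $\eps_0$.
\end{proposition}

We need two lemmas. The first is the linearity test of Blum, Luby and Rubinfeld \cite{BLR} for circle-valued functions, with the Fourier proof of \cite{BCHKS}.

\begin{lemma}\label{lem BLR}
Let $x,y,z:\Z/N\Z\to\T$ and $\eps=\E_{m,n}\|x(m)+y(n)-z(m+n)\|$. There is $\beta\in\frac1N\Z$ such that each of $x,y,z$ is within $\|\cdot\|_1$-distance $2\sqrt\eps$ of an affine sequence of slope $\beta$.
\end{lemma}
\begin{proof}
For $\beta\in\frac1N\Z/\Z$ put $\hat x(\beta)=\E_me(x(m)-m\beta)$, and similarly for $y$ and $z$. By Cauchy--Schwarz and Parseval,
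\[1-2\pi\eps\le\big|\E_{m,n}e\big(x(m)+y(n)-z(m+n)\big)\big|=\Big|\sum_\beta\hat x(\beta)\hat y(\beta)\overline{\hat z(\beta)}\Big|\le\max_\beta|\hat z(\beta)|.\]
So $\E_k\cos2\pi(z(k)-c-k\beta)\ge1-2\pi\eps$ for some $\beta$ and $c$. Since $1-\cos2\pi t\ge8\|t\|^2$, we get $\E_k\|z(k)-c-k\beta\|\le\sqrt\eps$. Hence
\[\E_{m,n}\|x(m)+y(n)-c-(m+n)\beta\|\le\eps+\sqrt\eps\le2\sqrt\eps.\]
Fixing a suitable $n$ gives the assertion for $x$, and fixing a suitable $m$ gives it for $y$.
\end{proof}

The second lemma turns approximate identities into an exact one.

\begin{lemma}\label{lem rigid}
Let $F,G,B:\Z^2\to\T$ be periodic, with $F$ affine in $m$, $G$ affine in $n$, and $B(m,n)=\gamma mn+\gamma_1m+\gamma_2n+\gamma_3$. If each of $\|D'_1F\|_1$, $\|D_1G\|_1$ and $\|F+G+B\|_1$ is at most $\eps=1/100$, then $\gamma=0$ in $\T$.
\end{lemma}
\begin{proof}
Every nonzero $\theta\in\T$ has a multiple with $\|k\theta\|\ge1/3$ and $k\ge1$. Comparing terms $k$ apart, we see that a periodic affine sequence of nonzero slope has $\|\cdot\|_1\ge1/6$. So if $H:\Z^2\to\T$ is periodic and affine in $n$, then
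\begin{equation}\label{eq slopes}
\text{the density of }\{m:H(m,\cdot)\text{ has nonzero slope}\}\text{ is at most }6\|H\|_1.
\end{equation}

Put $E=F+G+B$, and let $\ell(m)$ be the slope of $G(m,\cdot)$. For $h\ge1$ let $p_h$ be the density of the set of $m$ with $D_h\ell(m):=\ell(m+h)-\ell(m)\ne0$. Clearly $p_{h+1}\le p_h+p_1$, and \eqref{eq slopes} applied to $D_1G$ gives $p_1\le6\eps$.

Since $F$ and $B$ are affine in $m$, we have $D_kD_hG=D_kD_hE$, so $\|D_kD_hG\|_1\le4\eps$ for all $h$ and $k$. By \eqref{eq slopes}, the set of $m$ with $D_h\ell(m+k)\ne D_h\ell(m)$ has density at most $24\eps$. On the other hand, the pairs $(m,k)$ for which exactly one of these two values vanishes have density $2p_h(1-p_h)$. Averaging over $k$ gives
\[p_h(1-p_h)\le12\eps<3/16.\]
Thus no $p_h$ lies in $[1/4,3/4]$. As $p_1\le6\eps$ and $p_{h+1}\le p_h+6\eps$, induction shows that $p_h<1/4$ for every $h$. The last display then gives $p_h\le16\eps$.

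Finally, $D_hD'_1E=D_hD'_1F+D_h\ell+h\gamma$. Taking means of norms, we obtain
\[\|h\gamma\|\le4\eps+2\eps+p_h/2\le14\eps<1/3\]
for every $h\ge1$. Hence $\gamma=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop obstruction}]
Suppose there is a sequence of such tuples with mean error tending to $0$. We suppress the index, and all limits are taken along this sequence. By \eqref{E1} and Lemma \ref{lem BLR}, there are rational numbers $\beta,s,t$ such that the real sequences $a_m=s+m\beta$ and $b_n=t+n\beta$ satisfy
\[\E_m\|x(m)-a_m\|\to0,\qquad\E_n\|y(n)-b_n\|\to0.\]
(The intercepts $s,t$ are made rational by a small perturbation.) Moreover, the distance from $z$ to an affine sequence of slope $\beta$ tends to $0$, so \eqref{E2} gives $\|\beta-\alpha\|\to0$. Adding integers to $\beta$, we may assume that $\beta\to\alpha$ in $\R$.

Since $\alpha$ is irrational, the denominator of $\beta$ tends to infinity. For fixed $\tau>0$, the set of $m$ with $\{a_m\}\notin[\tau,1-\tau]$ therefore has density at most $2\tau+o(1)$. For all other $m$, the inequality $\|x(m)-a_m\|<\tau$ implies $|x(m)-\{a_m\}|<\tau$, because $x(m)\in[0,1]$. The same applies to $y$. So, with absolute values in $\R$,
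\begin{equation}\label{eq real}
\E_m|x(m)-\{a_m\}|\to0,\qquad\E_n|y(n)-\{b_n\}|\to0.
\end{equation}

Define $\T$-valued functions
\[F_0(m,n)=F(m,n)-a_m\fl{b_n},\quad G_0(m,n)=G(m,n)-b_n\fl{a_m},\quad B(m,n)=a_mb_n.\]
They are periodic: if $q$ is a common denominator of $\beta,s,t$, then modulo $1$ each of the three products has period $q^2$ in both variables. Also $F_0$ is affine in $m$, and $G_0$ is affine in $n$.

By \eqref{eq real}, replacing $\alpha,x(m),y(n)$ by $\beta,\{a_m\},\{b_n\}$ changes the right-hand sides of \eqref{E3}--\eqref{E5} by $o(1)$ in the mean. The right-hand side of \eqref{E3} becomes
\[(\fl{b_{n+1}}-\fl{b_n})\{a_m\}\equiv a_m\fl{b_{n+1}}-a_m\fl{b_n}\pmod1,\]
so $\|D'_1F_0\|_1\to0$. In the same way, \eqref{E4} gives $\|D_1G_0\|_1\to0$. Equations \eqref{E5} and \eqref{eq bracket} give $\|F_0+G_0+B\|_1\to0$.

The coefficient of $mn$ in $B$ is $\beta^2$, so Lemma \ref{lem rigid} shows that eventually $\beta^2\in\Z$. Since $\beta^2\to2$, eventually $\beta^2=2$. This is impossible, as $\beta$ is rational.
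\end{proof}

\subsection{Realization in an algebraic action}
The requirements that $F$ and $G$ be affine, and that $z$ depend only on $m+n$, define compact groups. It remains to recover $x$ and $y$ continuously from $F$ and $G$.

\begin{proof}[Proof of Theorem \ref{thm counter}]
First let $d=2$. Put $f_1=(u_1-1)^2$, $f_2=(u_2-1)^2$, $f_3=u_1-u_2$ and
\[X=X_{f_1}\times X_{f_2}\times X_{f_3}.\]
A point of $X$ is a triple $(F,G,Z)$ in which $F$ is affine in $m$, $G$ is affine in $n$, and $Z(m,n)=z(m+n)$ for some $z:\Z\to\T$. Let $\ell_F(n)$ be the slope of $F(\cdot,n)$, and $\ell_G(m)$ the slope of $G(m,\cdot)$.

For the solution \eqref{eq model}, both slope functions are
\begin{equation}\label{eq model slope}
\ell(n)=\alpha\fl{n\alpha}\equiv-\alpha\{n\alpha\}\pmod 1.
\end{equation}
The difference $\ell(n+1)-\ell(n)$ is $\alpha$ if $\{n\alpha\}<2-\alpha$, and $2\alpha$ otherwise. Consider the two arcs in $\T^2$ given by
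\[t\mapsto(-\alpha t,\alpha)\quad(0\le t\le2-\alpha),\qquad t\mapsto(-\alpha t,2\alpha)\quad(2-\alpha\le t\le1).\]
They are disjoint, and both parametrizations are injective because both intervals are shorter than $1/\alpha$. By the Tietze theorem, the parameter $t$ extends to a continuous function $\psi:\T^2\to[0,1]$. For an arbitrary point of $X$, define
\[x(m)=\psi\big(\ell_G(m),\ell_G(m+1)-\ell_G(m)\big),\qquad y(n)=\psi\big(\ell_F(n),\ell_F(n+1)-\ell_F(n)\big).\]
For the point $p_*\in X$ given by \eqref{eq model}, this recovers $x(m)=y(m)=\{m\alpha\}$.

Let $\Theta(p)$ be the error at $(0,0)$ of the tuple attached to $p\in X$. The function $\Theta$ is continuous, and $\Theta(\sigma^{(m,n)}p)$ is the error at $(m,n)$. By Proposition \ref{prop obstruction}, $\int\Theta\,d\nu\ge\eps_0$ for every periodic measure $\nu$. But $\Theta$ vanishes on the orbit closure of $p_*$, which carries an invariant probability measure. Hence $X$ does not have dense periodic measures.

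The $f_i$ are pairwise coprime, so $(g_1,g_2,g_3)\mapsto\sum g_if/f_i$ embeds the module $\bigoplus R_2/(f_i)$ in $R_2/(f)$. By duality $X$ is a factor of $X_f$, so $X_f$ does not have dense periodic measures either.

For $d>2$, restriction to $\Z^2\times\{0\}$ maps periodic measures to periodic measures of the planar system. Every invariant measure $\mu$ of the planar system is the image of an invariant measure, namely $\mu^{\otimes\Z^{d-2}}$. So periodic measures are again not dense.

Finally, $R_d/(f)$ is a cyclic module without additive torsion, so $X_f$ satisfies the dcc and is connected. If $g+(f)$ has finite orbit, then for some $k\ge1$ the polynomial $f$ divides both $(u_1^k-1)g$ and $(u_2^k-1)g$, and hence divides $g$. Thus no nontrivial character has finite orbit, and the action is ergodic.
\end{proof}

\begin{remark}
Each $X_{f_i}$ has dense periodic measures. For $X_{f_1}$, the marginal of an invariant measure on $K$ consecutive rows is invariant under an automorphism of $\T^{2K}$. Approximate it by a periodic measure using \cite[Theorem 1.1]{yaari}, repeat the block of rows periodically, average over $K$ vertical shifts, and let $K\to\infty$. The case of $X_{f_2}$ is symmetric, and $X_{f_3}$ is the full shift $\T^\Z$. So dense periodic measures do not pass to products of algebraic $\Z^2$-actions with the dcc. Compare \cite[Theorem 1.3]{yaari}, whose systems are not algebraic.
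\end{remark}

\section{Proofs of the other main results}\label{sec other}
To prove Theorem \ref{thm finite}, we use a third variable to test that $F$ and $G$ are affine, and then code the resulting measure with four symbols.

\begin{proof}[Proof of Theorem \ref{thm finite}]
Let $L_1,\dots,L_9$ be the surjective homomorphisms from $\Z^3$ to $\Z$ or $\Z^2$ that send $(m,n,k)$ to
\[m,\quad n,\quad m+n,\quad(m,n),\quad(k,n),\quad(m+k,n),\quad(n,m),\quad(k,m),\quad(n+k,m),\]
respectively. Let $\Omega_i$ be the range of $L_i$, on which $\Z^3$ acts by translation through $L_i$. Let $\Omega'=\bigsqcup\Omega_i$, and let $\Omega$ consist of two copies of $\Omega'$. Then $A^\Omega=C^{\Omega'}$ with $C=A^2$. Since $|C|\ge4$, we may assume that $\{0,1,2,3\}\subseteq C$.

\emph{Step 1: a measure on $[0,1]^{\Omega'}$.} Write points as $w=(w_1,\dots,w_9)$, so that $(T^gw)_i=w_i(\cdot+L_ig)$. Define $w^*$ by
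\[w_i^*(m)=\{m\alpha\}\quad(i\le3),\qquad w_i^*(m,n)=\{m\alpha\fl{n\alpha}\}\quad(i\ge4).\]
Let $\mu$ be an accumulation point of $K^{-3}\sum_{g\in Q_K}\delta_{T^gw^*}$ as $K\to\infty$. It is invariant, and we claim that it is not a limit of periodic measures.

There is a continuous function $\Theta$ such that $\Theta(T^{(m,n,k)}w)$ is the sum of
\[\|w_4(m,n)+w_5(k,n)-w_6(m+k,n)\|,\qquad\|w_7(n,m)+w_8(k,m)-w_9(n+k,m)\|,\]
and the error at $(m,n)$ of the tuple $(w_1,w_2,w_3,w_4,w_7^\top)$, where $w_7^\top(m,n)=w_7(n,m)$. It vanishes on the orbit of $w^*$, so $\int\Theta\,d\mu=0$. If the claim fails, there is a sequence of periodic points $w$ with $\eps:=\int\Theta\,d\m_w\to0$.

For such a $w$, let $N$ be a common period of all the $w_i$ in every variable. Apply Lemma \ref{lem BLR} to $w_4(\cdot,n),w_5(\cdot,n),w_6(\cdot,n)$ for each $n\bmod N$. By concavity of the square root, we obtain a periodic $F$, affine in $m$, with $\|F-w_4\|_1\le2\sqrt\eps$. Likewise there is a periodic $G$, affine in $n$, with $\|G-w_7^\top\|_1\le2\sqrt\eps$. The mean error of $(w_1,w_2,w_3,F,G)$ then tends to $0$, contradicting Proposition \ref{prop obstruction}.

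\emph{Step 2: coding.} By a \emph{row} of $w_i$ we mean $w_i$ itself if $i\le3$, and any $w_i(\cdot,n)$ if $i\ge4$. Let $B_i$ be the Borel set of elements of $(0,1)^{\Omega_i}$ all of whose rows are affine modulo $1$ with irrational slope.

We check that $w_i\in B_i$ for $\mu$-almost every $w$. On the orbit closure of $w^*$ all rows are affine modulo $1$, with slope $\alpha$ if $i\le3$. If $i\ge4$, then \eqref{eq model slope} and the equidistribution of $\{n\alpha\}$ show that the slope of any given row has the law of $-\alpha t$, with $t$ uniform in $[0,1]$. So almost surely all slopes are irrational. Each row then has at most one entry in $\{0,1\}$, and by invariance it almost surely has none.

Let $J$ apply $t\mapsto\fl{4t}$ to every coordinate. This map is injective on $B_i$. Indeed, if two rows have the same image, their difference modulo $1$ is an affine sequence that avoids $[1/4,3/4]$. An affine sequence of nonzero slope meets every closed arc of length $1/2$, so the difference is constant. The rows are dense in $(0,1)$, so a nonzero constant would put some pair of corresponding entries on opposite sides of $1/2$. Thus the rows coincide.

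By the Lusin--Souslin theorem \cite[Section 15.A]{kechris}, the inverse of $J|_{B_i}$ is a Borel map on a Borel set. So there are Borel functions $\phi_i:C^{\Omega_i}\to[0,1]$ with $\phi_i(Jw_i)=w_i(0)$ for $\mu$-almost every $w$. Let $\mu'=J_*\mu$, an invariant measure on $C^{\Omega'}$. Choose continuous functions $\phi_{i,j}:C^{\Omega_i}\to[0,1]$ that converge to $\phi_i$ in $L^1$ of the $i$th marginal of $\mu'$. Define continuous equivariant maps
\[\Phi_j:C^{\Omega'}\to[0,1]^{\Omega'},\qquad\Phi_j(c)_i(p)=\phi_{i,j}\big(c_i(\cdot+p)\big)\quad(p\in\Omega_i).\]
By invariance, each coordinate of $\Phi_j(Jw)$ converges in $L^1(\mu)$ to the same coordinate of $w$. Hence $(\Phi_j)_*\mu'\to\mu$. If $\mu'$ were a limit of periodic measures, then so would be every $(\Phi_j)_*\mu'$, and therefore $\mu$. This contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor hs}]
By \cite[Proposition A]{LV}, a Hilbert-Schmidt stable amenable group acts with dense periodic measures on the dual of each of its abelian normal subgroups. The duals of $R_2/(f)$ and $\bigoplus_\Omega\Z/2\Z$ are $X_f$ and $(\Z/2\Z)^\Omega$. So Theorems \ref{thm counter} and \ref{thm finite} show that neither group is Hilbert-Schmidt stable. By \cite{LL}, the group $Q\ltimes\bigoplus_\Omega B$ is permutation stable whenever $Q$ and $B$ are finitely generated abelian groups and $\Omega$ is a $Q$-set with finitely many orbits. This applies to the second group.
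\end{proof}

\end{document}
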